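\documentclass[onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

\begin{document}
\title{Cycle-Coupled Fountain Codes:\\ Linear Complexity with Optimal Finite-Length Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fountain code should deliver $k$ input packets from barely more than $k$
coded packets, at a cost linear in $k$. LT codes have overhead
$O(\sqrt k\log^2k)$ but cost $\Theta(k\log k)$, and the known guarantee for
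codes of linear cost is an overhead of $o(k)$. We couple an LT code of average
degree about $3.05$ with the cycle code of a random graph, so that the decoding
curves of the two components coincide. We prove that belief propagation (BP)
decodes this code in time $O(k)$ from $k+O(\sqrt{k\ln(1/\epsilon)})$ packets
with failure probability at most $\epsilon$, for any $\epsilon$ that is at least
inverse polynomial in $k$. This gives binary codes of length $n$ with
linear-time encoding and decoding whose gap to the capacity of the erasure
channel is $O(1/\sqrt n)$, which is the optimal order. We then add the packets
of a second, small fountain code and solve one batch of equations jointly. The
resulting code is decoded from $k+h$ packets with failure probability at most
$2^{-h}+k^{-c}$, for any fixed $c$, using $O(k)$ packet additions. This second
decoder also needs $O((k\log k)^{3/2})$ operations that do not depend on the
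packet length.
\end{abstract}

\section{Introduction}

Consider a source node that sends $k$ input packets to a sink node over a
channel that erases packets. With a fountain code, the source emits an
unlimited stream of independently generated linear combinations of the input
packets, and the sink decodes after collecting $k+h$ of them. The number $h$ is
the \emph{overhead}. The ideal fountain code \cite{byers,mitz} has almost no
overhead, spends constant time on each coded packet, and is decoded in time
linear in $k$. In this paper, we study how small the overhead can be when the
cost is linear.

\subsection{Overhead versus Complexity}

LT codes \cite{luby} are decoded with failure probability $\epsilon$ from an
overhead of $O(\sqrt k\ln^2(k/\epsilon))$, using $O(k\ln(k/\epsilon))$ packet
additions. Raptor codes \cite{raptor} have overhead $\xi k$ and cost
$O(k\ln(1/\xi))$, so the logarithmic factor returns when $\xi$ is polynomially
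small. Spatially coupled rateless codes \cite{sakata} have bounded degrees and
overhead $\xi k$ for any fixed $\xi>0$, as $k$ tends to infinity. RaptorQ codes
\cite{mono} show an overhead of a few packets in experiments over their
standardized range of $k$, but we know of no asymptotic proof of this behavior.

The same question arises for block codes on the binary erasure channel (BEC).
At a fixed error probability below $1/2$, the gap to capacity at length $n$ is
at least of order $n^{-1/2}$ \cite{ppv}. A family with gap $O(n^{-1/\mu})$ is
said to have \emph{scaling exponent} $\mu$. Polar codes with large kernels reach
any $\mu>2$ with complexity $O(n\log n)$ \cite{fhmv}. Pruned polar codes have a
finite scaling exponent with complexity $O(n\log\log n)$ \cite{wang}.
Repeat-accumulate ensembles achieve capacity with complexity $O(n)$
\cite{psu,ps}, but their analysis lets $n$ tend to infinity at a fixed gap. To
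our knowledge, it has been open whether linear complexity is compatible with the
optimal exponent $\mu=2$.

\subsection{Paper Contributions}

We answer this question in the affirmative. Theorem~\ref{the:bp} gives a
fountain code with overhead $O(\sqrt{k\ln(1/\epsilon)})$ whose ordinary belief
propagation (BP) decoder runs in time $O(k)$. It improves both the overhead and
the cost of LT codes. Corollary~\ref{cor:bec} derives linear-time codes for the
BEC with gap $O(n^{-1/2})$, with no logarithmic loss.

Theorem~\ref{the:batch} lowers the overhead to a constant while keeping the
number of packet additions linear. Its failure probability matches the usual
bound $2^{-h}$ for a dense random code, up to an additive $k^{-c}$. Finding
which additions to perform takes $O((k\log k)^{3/2})$ operations, so the total
running time of this decoder is linear in the file size only for long packets.

Our approach is related to the linearly-coupled fountain codes of Yang, Liew, You
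and Chen \cite{ylyc}, who studied achievable rates on multiple-access channels.
We use one of their ideas, which is to run the decoders of coupled codes in
rounds, and to certify progress by an increasing \emph{feasible curve}, on which
each component supplies what the other needs. In \cite{ylyc} the rates are a
constant below those for which the curve is feasible. We choose two components
whose curves agree exactly, and we certify the curve at finite length with a
total margin of $O(\sqrt k)$ packets. Our second decoder, like theirs, treats sums of
packets from two fountain codes by combining BP with Gaussian elimination on a
small \emph{batch} of equations. Such sums are imposed by the channel in
\cite{ylyc}. We introduce them on purpose, to make use of the equations that BP
leaves unused.

\subsection{Other Related Works}

Matching the curves of two component decoders is the classical route to capacity
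on the BEC \cite{tornado,exit}. Pfister, Sason and Urbanke \cite{psu} showed
that untransmitted variables allow such matching at bounded complexity. The
rational function behind our graph is of the self-matched type used by Pfister
and Sason \cite{ps}. Bounded-degree ensembles for general symmetric channels
were recently treated by Kasai \cite{kasai} through threshold saturation. The
small perturbation that we add to the matched degree distribution has the same
role as the one in the robust soliton distribution \cite{luby}.

Our analysis adapts three probabilistic tools. The clocks in
Lemma~\ref{lem:clock} follow Sellke's construction for epidemics \cite{sellke};
see Darling and Norris \cite{dn} for peeling on Poisson hypergraphs. The
exploration in Lemma~\ref{lem:core} is that of Janson and Luczak \cite{jl},
combined with Janson's treatment of percolation \cite{janson}.

Solving a small dense system between two sparse passes is the method of
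Richardson and Urbanke \cite{ru} and of inactivation decoding \cite{mono}. Our
second component resembles the permanently inactive symbols of RaptorQ. Hashing
through a linear-time code is due to Ishai \emph{et al.} \cite{ikos}. Druk and
Ishai \cite{di} used it to obtain random-like codes with linear-time encoding,
without a fast decoder.

\section{Problem Formulation}

\subsection{Fountain Codes and Their Cost}

A packet is a vector in $\ff_2^T$, where $T\ge1$ is arbitrary. An
\emph{addition} is the sum of two packets. A \emph{fountain code} first applies
a random $\ff_2$-linear \emph{precode} to the $k$ input packets and obtains
\emph{intermediate packets}. Each \emph{coded packet} is the sum of a random
list of intermediate packets. The lists are independent and identically
distributed (i.i.d.), and the length of a list is its \emph{degree}.

As usual, the precode and the lists are known to both nodes, and the erasures
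are independent of them. Any $n$ received packets therefore have i.i.d. lists.
We count additions, and separately all other operations, on a random-access
machine with words of $O(\log k)$ bits. Our decoders choose their additions from
the precode and the lists alone. On success, a decoder is thus a linear map that
recovers every possible input.

Throughout, $c\ge1$ is fixed and $k$ is sufficiently large in terms of $c$.
Constants in $O(\cdot)$ may depend on $c$.

\subsection{Performance Bounds}

No code can be decoded from fewer than $k$ packets. If each coded packet is a
uniformly random combination of the input packets, a union bound shows that
$k+h$ packets fail to determine the input with probability at most $2^{-h}$.

For the BEC with erasure probability $p\in(0,1)$, let $M^*(n,\epsilon)$ be the
largest size of a code with length $n$ and block error probability $\epsilon$.
For fixed $p$ and $\epsilon\in(0,1)$, it is known \cite{ppv} that
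\begin{equation}\label{eq:ppv}
 \log_2M^*(n,\epsilon)=(1-p)n-\sqrt{np(1-p)}\,Q^{-1}(\epsilon)+O(1),
\end{equation}
where $Q$ is the Gaussian tail function. We compare our codes with these bounds.

\section{Cycle-Coupled Fountain Codes}\label{sec:cc}

\subsection{Parameters}

Fix $\epsilon\in[k^{-c},1/2]$, and let
\begin{equation*}
 \rho=3-4\ln2\approx0.2274,\quad
 N=\Big\lceil\frac{k+\ln^3k}{\rho}\Big\rceil,\quad
 \Lambda=\ln\frac8\epsilon,\quad
 \eta=N^{-5/8},\quad
 \gamma=8C_0\sqrt{\Lambda/N},
\end{equation*}
where $C_0\ge1$ is the absolute constant of Lemma~\ref{lem:max} in the appendix.
Note that $\eta\le\gamma$ and $\gamma\eta^{-3/4}\to0$.

\emph{The graph.} For each $d\ge2$, take $\lfloor2^{2-d}N/d\rfloor$ vertices
with $d$ half-edges each. Since $\sum_{d\ge2}2^{2-d}=2$, this uses all but
$O(\log^2N)$ of $2N$ half-edges. Give each remaining half-edge a vertex of its
own. A uniformly random pairing of the half-edges forms a multigraph $G$ with
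$N$ edges. Its vertex degrees satisfy
\begin{equation}\label{eq:deg}
 d_v\le2\log_2N,\qquad \sum_vd_v^3\le23N,
\end{equation}
and it has at most $(4\ln2-2)N+O(\log^2N)\le N-k$ vertices.

\emph{The precode.} We put a packet on every edge so that the packets on the
half-edges of each vertex sum to zero. To do so, choose a spanning forest. At
least $k$ edges lie outside it. Put the input packets on $k$ of them and zero on
the others, and compute the forest edges from the leaves to the roots. The check
at a root then holds automatically, because each edge of its component appears
twice in the sum of that component's checks.

We also form $J=\lceil16(c+2)\rceil$ tables of $m=\lceil N^{7/16}\rceil$
\emph{buckets}. Each edge joins one uniformly random bucket in each table,
independently, and we compute the sum of each bucket. The edges and the bucket
sums are the intermediate packets. The whole precode takes $O(k)$ additions and
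$O(k)$ other operations.

\emph{The degree distribution.} For $0\le u\le1$, define
\begin{equation*}
 f(u)=\ln2-\operatorname{arccosh}(1+u/4).
\end{equation*}
The substitution $u=4(\cosh\theta-1)$, $0\le\theta\le\ln2$, gives
\begin{equation}\label{eq:f}
 f(0)=\ln2,\qquad f(1)=0,\qquad f'(u)=-\frac1{\sqrt{u(u+8)}},\qquad
 \int_0^1f(u)\,du=\rho.
\end{equation}
With $w=e^\theta-1\in[0,1]$, it also gives
\begin{equation}\label{eq:w}
 u=\frac{2w^2}{1+w},\qquad ue^{-f(u)}=w^2.
\end{equation}
Define
\begin{equation*}
 \Psi(z)=f(1-z)+4\gamma(1-z)^{-3/4},\qquad
 \Phi(z)=\Psi\Big(\frac z{1+\eta}\Big)=\sum_{d\ge1}d\,\nu_dz^{d-1}.
\end{equation*}
The function $f(1-z)$ vanishes at $z=0$ and has derivative
$(1-z)^{-1/2}(9-z)^{-1/2}$. Hence every $\nu_d$ is positive. Let
$\nu=\sum_d\nu_d=\int_0^1\Phi(z)\,dz$. By \eqref{eq:f},
\begin{equation}\label{eq:nu}
 \rho-\eta\le\nu\le\rho+16\gamma.
\end{equation}

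\emph{The coded packets.} Let $n^*=N\nu+Jm(c+2)\ln N$. With probability
$N\nu/n^*$, a coded packet is a \emph{main} packet. It has degree $d$ with
probability $\nu_d/\nu$, and its list consists of $d$ independent uniformly
random edges. Otherwise it is a \emph{side} packet, equal to a uniformly random
bucket sum. We call this code a \emph{cycle-coupled fountain code}.

We have $\Phi(1+\eta/2)\le\ln2+4\gamma(\eta/3)^{-3/4}=\ln2+o(1)$. The mean
degree of a main packet is $\Phi(1)/\nu$, so the mean degree of a coded packet
is at most $(\ln2)/\rho+o(1)<3.05$. Further, if $e^\theta=1+\eta/2$, the degree
$d$ of a coded packet satisfies
$\E e^{\theta d}\le1+\theta\,\E[de^{\theta d}]\le e^{4\theta}$. By Markov's
inequality, for every $n$,
\begin{equation}\label{eq:total}
 \Pr\{n\text{ coded packets have total degree above }5n\}\le e^{-\eta n/3}.
\end{equation}

\begin{remark}
Discarding degrees above $N^{2/3}$ and rounding the probabilities to $O(\log k)$
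bits changes the law of $O(k)$ lists by $o(k^{-c})$ in total variation. The
degree distribution can therefore be stored in a table of size $o(k)$.
\end{remark}

\subsection{BP Decoding}

Each vertex, each bucket and each received packet gives a linear equation in the
intermediate packets. The BP decoder repeatedly finds an equation with exactly
one unknown term and solves it, where terms are counted with multiplicity. The
final set of unknown packets does not depend on the order of the steps, and it
can only shrink when more packets are received. With one counter for each
equation, the cost is proportional to the total number of terms.

For the analysis, we order the steps in rounds. For a set $U$ of edges, let
$\core(U)$ be the largest subset of $U$ in which no vertex has exactly one
half-edge. If $U$ is the set of unknown edges, the vertex equations reduce it to
$\core(U)$. Let $U_0$ be the core of the whole edge set. Round $i\ge0$ has two
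stages:
\begin{itemize}
\item Stage 1: An edge $e\in U_i$ is \emph{hit} if some received main packet has
$e$ in one position and edges outside $U_i$ in all other positions. All hit
edges are recovered.
\item Stage 2: The vertex equations are used, so that $U_{i+1}$ is the core of
the set of edges in $U_i$ that were not hit.
\end{itemize}
Let $U_\infty$ be the final set. The buckets are used only after these rounds.

\subsection{Analysis}

\begin{theorem}\label{the:bp}
There is an absolute constant $C$ with the following property. For every
$c\ge1$, all sufficiently large $k$ and all $\epsilon\in[k^{-c},1/2]$, the
cycle-coupled fountain code has a precode of cost $O(k)$ and mean degree below
$3.05$. From
\begin{equation*}
 n=k+\big\lceil C\sqrt{k\ln(1/\epsilon)}\big\rceil
\end{equation*}
received packets, the BP decoder recovers all input packets with probability at
least $1-\epsilon$, using $O(k)$ additions and $O(k)$ other operations.
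\end{theorem}

The proof is given in Section~\ref{sec:proof}. We first replace the main packets
by independent clocks. Suppose that the number of received packets is Poisson
with mean $n^*$. Then each ordered $d$-tuple of edges is the list of a Poisson
number of main packets with mean $\nu_dN^{1-d}$, independently of all other
tuples.

Give each edge $e$ an independent exponential \emph{clock} $E_e$ of mean one,
and define the decreasing family of sets
\begin{equation*}
 \cC(\tau)=\core(\{e:E_e>\tau\}),\qquad \tau\ge0.
\end{equation*}
Let $\tau_{-1}=0$ and $\tau_i=\Phi(1-|\cC(\tau_{i-1})|/N)$ for $i\ge0$. This
sequence is nondecreasing and takes finitely many values. Its limit satisfies
\begin{equation}\label{eq:fix}
 \tau_\infty=\Phi(1-|\cC(\tau_\infty)|/N).
\end{equation}

\begin{lemma}\label{lem:clock}
Given $G$, the set $U_\infty$ has the same distribution as $\cC(\tau_\infty)$.
\end{lemma}
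\begin{IEEEproof}
For $e\in U_i$, let $T_i(e)$ be the set of tuples with $e$ in one position and
edges outside $U_i$ in the others. These sets are disjoint for different $e$.
Each has total Poisson mean
\begin{equation*}
 \sum_d\nu_dN^{1-d}\,d\,(N-|U_i|)^{d-1}=\Phi(1-|U_i|/N)=:\sigma_i.
\end{equation*}
Put $T_{-1}(e)=\emptyset$ and $\sigma_{-1}=0$, and condition on the rounds
before round $i$. If $e\in U_i$, no packet has its list in $T_{i-1}(e)$, since
$e$ has not been hit. For $i\ge1$, a tuple in $T_i(e)\setminus T_{i-1}(e)$ has
at least two positions in $U_{i-1}$, and hence in every $U_j$ with $j<i$. The
earlier rounds do not depend on such a tuple. Therefore the edges of $U_i$ are
hit independently, each with probability $1-e^{-(\sigma_i-\sigma_{i-1})}$.

Now consider the process in which $e\in U_i$ is hit when $E_e\le\sigma_i$. The
clocks are memoryless, so this process has the same transition probabilities.
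Also, $\cC(\tau')=\core(\{e\in\cC(\tau):E_e>\tau'\})$ for $\tau'\ge\tau$. By
induction, this process has $U_i=\cC(\tau_{i-1})$ and $\sigma_i=\tau_i$.
\end{IEEEproof}

\subsection{Geometric Characterization}

Following \cite{ylyc}, we call a point $(\tau,u)$ with $0\le u\le1$
\emph{feasible} if
\begin{equation*}
 |\cC(\tau)|\le uN\qquad\text{and}\qquad\tau<\Phi(1-u).
\end{equation*}
The first condition concerns the graph and the second concerns the main packets.
By \eqref{eq:fix} and the monotonicity of $\Phi$, no feasible point has first
coordinate $\tau_\infty$. Thus a feasible curve whose first coordinate covers
$[0,\bar\tau]$ certifies that $\tau_\infty>\bar\tau$.

In the limit of large $k$, both conditions have the same boundary $\tau=f(u)$.
We follow a curve slightly above it. For $\eta\le u\le1$, define
\begin{equation*}
 \delta(u)=\gamma u^{-3/4},\qquad \tau(u)=f(u)+\delta(u),\qquad
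 x(u)=\sqrt{ue^{\delta(u)}}.
\end{equation*}
We have $\delta(u)=o(1)$ uniformly in this range. So $\tau(u)$ is strictly
decreasing, $x(u)$ is strictly increasing, and there is a unique $u^*\in(\eta,1)$
with $x(u^*)=1$. Moreover, $1-u^*=(1+o(1))\gamma$, and \eqref{eq:f} gives
\begin{equation}\label{eq:start}
 \tau(u^*)=(4/3+o(1))\gamma.
\end{equation}
The next lemma controls the graph along the whole curve at once.

\begin{lemma}\label{lem:core}
With probability at least $1-2e^{-\Lambda}$ over $G$ and the clocks,
\begin{equation*}
 |\cC(\tau(u))|\le Nu\,(1+\delta(u)/4)\qquad\text{for all }u\in[\eta,u^*].
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Give each half-edge $a$ an exponential variable $\xi_a$ of mean two and a label
$\zeta_a$ uniform on $[0,1]$, all independent. The clock of an edge will be the
smaller of its two values of $\xi$.

\emph{Step 1: Generating the graph.} We pair the half-edges in steps
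$j=0,\ldots,N-1$, starting with $x_0=1$. If $x_j\ge x(\eta)$, define
$u_j\in[\eta,u^*]$ by $x(u_j)=x_j$. In this case, call an unpaired half-edge $a$
\emph{loose} if $\xi_a\le\tau(u_j)$, or if it is the only unpaired half-edge at
its vertex with $\xi>\tau(u_j)$. Select the first loose half-edge in a fixed
order. If there is none, or if $x_j<x(\eta)$, select the first unpaired
half-edge. Pair the selected half-edge with the other unpaired half-edge of
largest label, and let $x_{j+1}$ be that label.

The selection does not use the labels of the unpaired half-edges. By induction,
given $\xi$ and the steps before $j$, these labels are i.i.d. uniform on
$[0,x_j]$. Each partner is therefore uniformly random, and the pairing is
uniform and independent of $\xi$. So $G$ and the clocks have the required law.

The ratios $x_{j+1}/x_j$ are independent, and the $j$-th is distributed as the
maximum of $2(N-j)-1$ uniform variables. Let $y_1>\cdots>y_N$ be the square
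roots of $N$ i.i.d. uniform variables, and let $y_0=1$. The ratios
$y_{j+1}/y_j$ are independent maxima of $2(N-j)$ uniform variables. We can thus
couple the sequences so that $x_j\le y_j$ for all $j$. With
$Y(t)=|\{i\ge1:y_i^2<t\}|$, we get
\begin{equation}\label{eq:Y}
 N-j\ge Y(x_j^2).
\end{equation}

\emph{Step 2: Two counts.} Say that $a$ is \emph{present} at $u$ if
$\xi_a>\tau(u)$ and $\zeta_a\le x(u)$. This event increases with $u$, and it is
independent for different half-edges. By \eqref{eq:w}, its probability is
$e^{-\tau(u)/2}x(u)=w$, where $u=2w^2/(1+w)$. Let $H(u)$ be the number of
present half-edges whose vertex has at least two present half-edges. A vertex of
degree $d$ contributes $dw(1-(1-w)^{d-1})$ to its mean. Hence
\begin{equation*}
 \E H(u)\le\sum_{d\ge2}2^{2-d}N\,w\big(1-(1-w)^{d-1}\big)
 =2N\,\frac{2w^2}{1+w}=2Nu.
\end{equation*}
As a process in $t=w^2$, the count $H$ has the same law as the count obtained
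when $a$ is present if an independent uniform variable is at most $\sqrt t$. The
mean contribution of a vertex of degree $d$ has derivative at most $d^2$ in $t$.
By \eqref{eq:deg}, Lemma~\ref{lem:max} applies to this process. It also applies
to $Y$, with all $d_v=1$.

We have $u/2\le w^2\le u$ and $u\le x(u)^2\le2u$, and
$C_0\sqrt{N\Lambda}\,u^{1/4}=Nu\delta(u)/8$. So, with probability at least
$1-2e^{-\Lambda}$, for all $u\in[\eta,u^*]$,
\begin{equation}\label{eq:counts}
 \tfrac12H(u)\le Nu\big(1+\delta(u)/4\big)
 <Nu\big(1+\delta(u)/2\big)\le Y(x(u)^2).
\end{equation}
Assume \eqref{eq:counts} from now on.

\emph{Step 3: Bounding the core.} Consider a step $j$ with $x_j\ge x(\eta)$. All
unpaired half-edges have labels at most $x_j$, so those that are not loose are
counted by $H(u_j)$. By \eqref{eq:Y} and \eqref{eq:counts}, there are
$2(N-j)>H(u_j)$ unpaired half-edges. Hence a loose half-edge is selected.

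Fix $u\in[\eta,u^*]$. We claim that no edge formed in a step with $x_j\ge x(u)$
belongs to $\cC(\tau(u))$. In such a step, $\tau(u_j)\le\tau(u)$. Suppose that
the claim first fails at step $j$, with selected half-edge $a$. Then
$\xi_a>\tau(u)$, and the vertex of $a$ has another half-edge $a'$ in the core.
This half-edge satisfies $\xi_{a'}>\tau(u)$, and it is unpaired at the start of
step $j$ because the claim holds for the earlier steps. So $a$ is not loose, a
contradiction.

Thus every half-edge of $\cC(\tau(u))$ is still unpaired after these steps, and
its label is at most $x(u)$. It is therefore present at $u$, as is another
half-edge of the core at the same vertex. This gives $2|\cC(\tau(u))|\le H(u)$,
and \eqref{eq:counts} completes the proof.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{the:bp}}\label{sec:proof}

First let the number of received packets be Poisson with mean $n^*$, and assume
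the event of Lemma~\ref{lem:core}. We exhibit a feasible curve. For
$0\le\tau\le\tau(u^*)$, the point $(\tau,1)$ is feasible by \eqref{eq:start},
since $\Phi(0)=4\gamma$.

For $u\in[\eta,u^*]$, write $\delta=\delta(u)$ and $u'=u(1+\delta/4)$. Then
$u'\le x(u)^2\le1$ and $|\cC(\tau(u))|\le u'N$. We have
\begin{equation*}
 \Phi(1-u')=f(v)+4\gamma v^{-3/4},\qquad
 v=\frac{u'+\eta}{1+\eta}\le u+\frac{u\delta}4+\eta\le\frac{9u}4.
\end{equation*}
The term $4\gamma v^{-3/4}$ is at least $4(4/9)^{3/4}\delta>2\delta$. Also,
$f$ is decreasing, $|f'|\le(8u)^{-1/2}$ on $[u,1]$, and
$\eta\le\gamma\le\delta\sqrt u$. Therefore
\begin{equation*}
 f(v)\ge f(u)-\frac{u\delta/4+\eta}{\sqrt{8u}}
 \ge f(u)-\frac{5\delta}{4\sqrt8}>f(u)-\frac\delta2.
\end{equation*}
Thus $\Phi(1-u')>\tau(u)$, and $(\tau(u),u')$ is feasible. These points cover
all first coordinates in $[0,\tau(\eta)]$, so $\tau_\infty>\tau(\eta)$. By
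Lemmas~\ref{lem:clock} and~\ref{lem:core},
\begin{equation*}
 \Pr\{|U_\infty|>2N^{3/8}\}\le2e^{-\Lambda}.
\end{equation*}

The buckets recover the remaining edges. Each bucket sum is received a Poisson
number of times with mean $(c+2)\ln N$. So all are received, except with
probability $JmN^{-c-2}=o(k^{-c})$. The bucket assignments are independent of
$U_\infty$. Given a set $U_\infty$ of size at most $2N^{3/8}$, the probability
that one of its edges shares a bucket with another of its edges in every table
is at most
\begin{equation*}
 2N^{3/8}\big(2N^{-1/16}\big)^J=o(k^{-c}).
\end{equation*}
Otherwise, each edge of $U_\infty$ is the only unknown term of some bucket
equation, and it is recovered.

Finally, \eqref{eq:nu} gives $n^*\le k+16\gamma N+o(\sqrt k)$, and
$\Lambda\le4\ln(1/\epsilon)$. For a sufficiently large absolute constant $C$, we
thus have $n\ge n^*+\sqrt{2n^*\Lambda}+\Lambda$. The Poisson number of packets
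exceeds $n$ with probability at most $e^{-\Lambda}$, and additional packets
cannot hurt BP decoding. We let the decoder declare failure if the $n$ packets
have total degree above $5n$, which has probability $o(k^{-c})$ by
\eqref{eq:total}. Its cost is then always $O(k)$, and it fails with probability
at most $3e^{-\Lambda}+o(k^{-c})\le\epsilon$.\hfill\IEEEQED

\subsection{Achievable Rates}

\begin{corollary}\label{cor:bec}
There is an absolute constant $C'$ with the following property. Fix $p\in(0,1)$
and $c\ge1$. For all sufficiently large $n$ and all $\epsilon\in[n^{-c},1/2]$,
there is a binary linear code of length $n$ and rate at least
\begin{equation*}
 1-p-C'\sqrt{\frac{\ln(1/\epsilon)}n}
\end{equation*}
that is encoded and decoded in time $O(n)$, with block error probability at most
$\epsilon$ on the BEC with erasure probability $p$. The constant in $O(n)$
depends only on $c$.
\end{corollary}
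\begin{IEEEproof}
Let $T=1$ and $k=\lceil(1-p)n-C'\sqrt{n\ln(1/\epsilon)}\rceil$. Apply
Theorem~\ref{the:bp} with $c+1$ and $\epsilon/4$, and transmit $n$ coded
packets. If $C'$ is large enough, Hoeffding's inequality shows that the required
number of packets arrives with probability at least $1-\epsilon/4$. The error
probability averaged over the code is then at most $\epsilon/2$. By Markov's
inequality and \eqref{eq:total}, some realization has error probability at most
$\epsilon$ and total degree at most $5n$.
\end{IEEEproof}

By \eqref{eq:ppv}, the order $n^{-1/2}$ cannot be improved for any fixed
$\epsilon<1/2$.

\section{Fountain Codes with Constant Overhead}

We now add to each coded packet a packet of a second fountain code, which
encodes a short hash of the input. All maps in this section are $\ff_2$-linear.
We analyze them on bits and apply them to packets coordinate by coordinate.

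\subsection{Parameters}

We use the following result of Spielman.

\begin{proposition}[\cite{spielman}]\label{prop:sp}
There is a constant $\beta>0$ such that, for every $\ell$, some binary linear
code of dimension $\ell$ and length $O(\ell)$ has minimum distance at least
$\beta\ell$ and is encoded with $O(\ell)$ additions.
\end{proposition}

\begin{lemma}\label{lem:hash}
For large $\ell$ and $r\le\ell^{2/3}$, there is a random linear map
$P:\ff_2^\ell\to\ff_2^r$, computed with $O(\ell)$ additions, that is injective
on any fixed subspace of dimension $s$ with probability at least $1-2^{s+1-r}$.
\end{lemma}
\begin{IEEEproof}
Encode the input by Proposition~\ref{prop:sp}. Independently for each coordinate
of the codeword, discard it with probability $1/2$, and otherwise add it to a
uniformly random output. If $\bx\ne0$, its codeword has weight $W\ge\beta\ell$.
Fourier inversion gives
\begin{equation*}
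 \Pr\{P\bx=0\}=2^{-r}\sum_{i=0}^r\binom ri\Big(1-\frac ir\Big)^W
 \le2^{-r}\big(1+e^{-W/r}\big)^r\le2^{1-r}.
\end{equation*}
Take a union bound over the subspace.
\end{IEEEproof}

\begin{lemma}\label{lem:bias}
For large $k$ and $\sqrt k\le r\le k^{0.51}$, there is a linear map
$L:\ff_2^r\to\ff_2^M$ with $M=\lceil k^{3/4}\rceil$, computed with $O(k)$
additions, such that
\begin{equation*}
 \Big|\frac1M\sum_{i=1}^M(-1)^{(L\bz)_i}\Big|\le k^{-1/10}
 \qquad\text{for all }\bz\ne0.
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Encode $\bz$ by Proposition~\ref{prop:sp}. Let each output include each
coordinate of the codeword independently with probability $q=(\ln k)/(\beta r)$.
For $\bz\ne0$, the $M$ signs are independent, with mean between $0$ and
$(1-2q)^{\beta r}\le k^{-2}$. By Hoeffding's inequality, the bound fails for
some $\bz$ with probability at most $2^{r+1}\exp(-Mk^{-1/5}/8)=o(1)$. The
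expected number of additions is $O(r+M\log k)=o(k)$. Hence a random choice has
both properties with probability $1-o(1)$.
\end{IEEEproof}

Let code A be the code of Theorem~\ref{the:bp} with $c+1$ in place of $c$ and
$\epsilon=k^{-c-1}$. It is decoded from $k+g$ packets, where
$g=\Theta(\sqrt{k\log k})$. Put $r=2g$. Choose $P:\ff_2^k\to\ff_2^r$ by
Lemma~\ref{lem:hash}, independently of code A, and fix $L$ as in
Lemma~\ref{lem:bias}.

For an input $\bx$, the precode computes the intermediate packets of code A and
the $M$ packets $LP\bx$. A B-packet is the sum of $b=\lceil10(c+2)\rceil$
independent uniformly random entries of $LP\bx$. Each coded packet is the sum of
an A-packet and an independent B-packet. The precode takes $O(k)$ additions, and
the mean degree is below $b+3.05$.

\subsection{Batched Decoding}

Suppose that $n=k+h$ packets are received. We may assume $0\le h\le g$, by
ignoring any further packets. The received vector is
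\begin{equation*}
 \by=A\bx+BP\bx,
\end{equation*}
where the rows of $A$ and $B$ describe the A-packets and the B-packets.

The decoder draws $g-h$ further lists of code A, with matrix $A'$. The values
$A'\bx$ are not received and are treated as unknowns. It then runs the BP
decoder of Theorem~\ref{the:bp} on the $k+g$ lists, without packet values. If
this succeeds, it yields a linear map $D$ with
\begin{equation*}
 D(A\bx,A'\bx)=\bx\qquad\text{for all }\bx,
\end{equation*}
and each of $A$, $A'$ and $D$ is computed with $O(k)$ additions.

The \emph{batch} consists of the unknowns $\bw=(\bz,\bv)$, whose true value is
$(P\bx,A'\bx)$. Its size $s=r+g-h$ lies between $2g$ and $3g$. Define
\begin{align*}
 X(\by,\bw)&=D(\by+B\bz,\ \bv),\\
 R(\by,\bw)&=\big(AX+B\bz+\by,\ \ PX+\bz,\ \ A'X+\bv\big),
\end{align*}
where $X=X(\by,\bw)$ in the second line. Both maps are linear and are computed
with $O(k)$ additions. The true value of $\bw$ satisfies $X(\by,\bw)=\bx$ and
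$R(\by,\bw)=0$.

The decoder draws an independent map $P'$ from Lemma~\ref{lem:hash}, which takes
the $k+g+r$ coordinates of $R$ to $2s$ outputs. It then proceeds as follows:
\begin{enumerate}
\item Compute the $2s\times s$ binary matrix of $\bw\mapsto P'R(0,\bw)$, and
find a left inverse $F$ by Gaussian elimination. Declare failure if there is
none.
\item Compute $\bw=FP'R(\by,0)$, and output $X(\by,\bw)$.
\end{enumerate}
Since the true value of $\bw$ satisfies $R(0,\bw)=R(\by,0)$, the output is
correct whenever $F$ exists.

\subsection{Analysis}

\begin{theorem}\label{the:batch}
For every $c\ge1$ and all sufficiently large $k$, the above fountain code has a
precode of $O(k)$ additions and mean degree $O(1)$. For every $h\ge0$, the
batched decoder recovers all input packets from $k+h$ received packets with
probability at least
\begin{equation*}
 1-2^{-h}-k^{-c}.
\end{equation*}
It uses $O(k)$ additions and $O((k\log k)^{3/2})$ other operations.
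\end{theorem}
\begin{IEEEproof}
We first bound the cost. Step 1 evaluates a circuit of size $O(k)$ on $s$ unit
vectors and inverts a matrix. It takes $O(ks+s^3)=O((k\log k)^{3/2})$ operations
and does not touch the packets.

In Step 2, everything except the multiplication by $F$ takes $O(k)$ additions.
For $F$ we use Lupanov's method \cite{lupanov}. Split its $2s$ inputs into
groups of size at most $\lfloor\log_2s\rfloor$, and compute all subset sums of
each group with at most $s$ additions. Each of the $s$ outputs then needs one
addition for each group. The total is $O(s^2/\log s)=O(k)$.

We next bound the failure probability for $h\le g$. The map $D$ exists except
with probability $k^{-c-1}$. When it exists, the matrices $A$ and $A'$ together
have rank $k$, so $\dim\ker A\le g$. By Lemma~\ref{lem:hash}, the map $P$ is
then injective on $\ker A$, except with probability $2^{1-g}$.

Now condition on $A$ and $P$, and fix $\bx$ with $P\bx\ne0$. By
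Lemma~\ref{lem:bias}, the coordinates of $BP\bx$ are independent bits, each of
which takes either value with probability at most
$(1+k^{-b/10})/2\le(1+k^{-c-2})/2$. Since $n\le2k$, the probability that some
such $\bx$ satisfies $A\bx+BP\bx=0$ is at most
\begin{equation*}
 2^k\,2^{-n}(1+k^{-c-2})^{n}\le2^{-h}+3k^{-c-1}.
\end{equation*}
Outside these three events, $D$ exists and $A+BP$ is injective.

In that case, $\bw\mapsto R(0,\bw)$ is injective. Indeed, suppose that
$R(0,\bw)=0$, and put $\bx'=X(0,\bw)$. Then $\bz=P\bx'$, $\bv=A'\bx'$ and
$(A+BP)\bx'=0$. So $\bx'=0$, and hence $\bw=0$. By Lemma~\ref{lem:hash}, the map
$P'$ is injective on the image of $\bw\mapsto R(0,\bw)$, except with probability
$2^{1-s}$. When it is, $F$ exists.

The total failure probability is at most $2^{-h}+4k^{-c-1}+2^{2-g}$. If more
than $k+g$ packets are received, the same bound holds with $2^{-g}$ in place of
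$2^{-h}$. In both cases it is at most $2^{-h}+k^{-c}$ for large $k$.
\end{IEEEproof}

\begin{remark}
Counting $T$ operations for each addition, the decoding time is
$O(kT+(k\log k)^{3/2})$. This is linear in the file size $kT$ when
$T\ge\sqrt k\log^{3/2}k$.
\end{remark}

\section{Concluding Remarks}

We used the feasible curves of linearly-coupled fountain codes to
study the finite-length performance of erasure codes with linear complexity.
With an exactly matched pair of components, ordinary BP decoding attains the
optimal scaling on the BEC in linear time. One further batch of
$O(\sqrt{k\log k})$ unknowns gives constant overhead with a linear number of
packet additions. Our results are asymptotic, and we have not optimized the
constants. We have not shown that constant overhead is possible in linear total
time for short packets, which would require a faster way to solve the batch.

\appendix[A Maximal Inequality]

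\begin{lemma}\label{lem:max}
There is an absolute constant $C_0\ge1$ such that the following holds for all
sufficiently large $N$. Let $Z(t)=\sum_vZ_v(t)$, $0\le t\le1$, be a sum of
independent nondecreasing processes. Suppose that $Z_v(0)=0$, $Z_v(1)\le d_v$ and
\begin{equation*}
 \E[Z_v(t)-Z_v(t')]\le d_v^2(t-t')\qquad\text{for }t'\le t,
\end{equation*}
where the positive integers $d_v$ satisfy \eqref{eq:deg}. If
$1\le\Lambda\le\ln^2N$, then with probability at least $1-e^{-\Lambda}$,
\begin{equation*}
 |Z(t)-\E Z(t)|\le C_0\sqrt{N\Lambda}\;t^{1/4}
 \qquad\text{for all }t\in[N^{-2/3},1].
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Let $\ell_0=\lceil\log_2N\rceil$. For $0\le\ell\le\ell_0$, consider the $2^\ell$
dyadic intervals of length $2^{-\ell}$, and put $\lambda_\ell=\Lambda+2\ell+2$.
The increment of $Z$ over one such interval is a sum of independent terms in
$[0,2\log_2N]$. Its variance is at most
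$\sum_vd_v^32^{-\ell}\le23N2^{-\ell}$. By Bernstein's inequality, it differs
from its mean by at most
\begin{equation}\label{eq:bern}
 \sqrt{46N2^{-\ell}\lambda_\ell}+2\lambda_\ell\log_2N,
\end{equation}
except with probability $2e^{-\lambda_\ell}$. Since
$\sum_\ell2^{\ell+1}e^{-\lambda_\ell}\le e^{-\Lambda}$, all these bounds hold
together with probability at least $1-e^{-\Lambda}$.

If $t$ is a positive multiple of $2^{-\ell_0}$, then $(0,t]$ is a disjoint union
of dyadic intervals of distinct lengths $2^{-\ell}\le t$. For these lengths,
\begin{equation*}
 \sqrt{2^{-\ell}\lambda_\ell}\le\sqrt\Lambda\;t^{1/4}\,2^{-\ell/4}\sqrt{2\ell+3}.
\end{equation*}
Summing \eqref{eq:bern} over $\ell$ bounds $|Z(t)-\E Z(t)|$ by an absolute
constant times $\sqrt{N\Lambda}\,t^{1/4}+\ln^4N$.

A general $t\ge N^{-2/3}$ lies between two consecutive multiples of
$2^{-\ell_0}$, both at most $2t$. Between them, $Z$ is monotone and $\E Z$
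changes by at most $23$. Finally, $\sqrt{N\Lambda}\,t^{1/4}\ge N^{1/3}$, which
absorbs the additive terms.
\end{IEEEproof}

\begin{thebibliography}{99}

\bibitem{byers}
J.~W. Byers, M.~Luby, M.~Mitzenmacher, and A.~Rege, ``A digital fountain
approach to reliable distribution of bulk data,'' in \emph{Proc. ACM SIGCOMM},
1998.

\bibitem{mitz}
M.~Mitzenmacher, ``Digital fountains: A survey and look forward,'' in
\emph{Proc. IEEE Information Theory Workshop}, 2004.

\bibitem{luby}
M.~Luby, ``LT codes,'' in \emph{Proc. IEEE FOCS}, 2002.

\bibitem{raptor}
A.~Shokrollahi, ``Raptor codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{sakata}
K.~Sakata, K.~Kasai, and K.~Sakaniwa, ``Spatially-coupled precoded rateless
codes with bounded degree achieve the capacity of BEC under BP decoding,'' in
\emph{Proc. IEEE ISIT}, 2014.

\bibitem{mono}
A.~Shokrollahi and M.~Luby, ``Raptor codes,'' \emph{Found. Trends Commun. Inf.
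Theory}, vol.~6, 2011.

\bibitem{ppv}
Y.~Polyanskiy, H.~V. Poor, and S.~Verd\'u, ``Channel coding rate in the finite
blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, 2010.

\bibitem{fhmv}
A.~Fazeli, H.~Hassani, M.~Mondelli, and A.~Vardy, ``Binary linear codes with
optimal scaling: Polar codes with large kernels,'' \emph{IEEE Trans. Inf.
Theory}, vol.~67, 2021.

\bibitem{wang}
H.-P. Wang and I.~M. Duursma, ``Log-logarithmic time pruned polar coding,''
\emph{IEEE Trans. Inf. Theory}, vol.~67, 2021.

\bibitem{psu}
H.~D. Pfister, I.~Sason, and R.~Urbanke, ``Capacity-achieving ensembles for the
binary erasure channel with bounded complexity,'' \emph{IEEE Trans. Inf.
Theory}, vol.~51, 2005.

\bibitem{ps}
H.~D. Pfister and I.~Sason, ``Accumulate-repeat-accumulate codes:
Capacity-achieving ensembles of systematic codes for the erasure channel with
bounded complexity,'' \emph{IEEE Trans. Inf. Theory}, vol.~53, 2007.

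\bibitem{ylyc}
S.~Yang, S.~C. Liew, L.~You, and Y.~Chen, ``Linearly-coupled fountain codes,''
arXiv preprint, Oct. 2014.

\bibitem{tornado}
M.~Luby, M.~Mitzenmacher, M.~A. Shokrollahi, and D.~A. Spielman, ``Efficient
erasure correcting codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~47, 2001.

\bibitem{exit}
A.~Ashikhmin, G.~Kramer, and S.~ten Brink, ``Extrinsic information transfer
functions: Model and erasure channel properties,'' \emph{IEEE Trans. Inf.
Theory}, vol.~50, 2004.

\bibitem{kasai}
K.~Kasai, ``Spatially coupled MacKay-Neal codes achieve capacity on BMS channels
at fixed degrees,'' arXiv:2609.15526, 2026.

\bibitem{sellke}
T.~Sellke, ``On the asymptotic distribution of the size of a stochastic
epidemic,'' \emph{J. Appl. Probab.}, vol.~20, 1983.

\bibitem{dn}
R.~W.~R. Darling and J.~R. Norris, ``Structure of large random hypergraphs,''
\emph{Ann. Appl. Probab.}, vol.~15, 2005.

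\bibitem{jl}
S.~Janson and M.~J. Luczak, ``A simple solution to the $k$-core problem,''
\emph{Random Struct. Algorithms}, vol.~30, 2007.

\bibitem{janson}
S.~Janson, ``On percolation in random graphs with given vertex degrees,''
\emph{Electron. J. Probab.}, vol.~14, 2009.

\bibitem{ru}
T.~J. Richardson and R.~L. Urbanke, ``Efficient encoding of low-density
parity-check codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~47, 2001.

\bibitem{ikos}
Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky, and A.~Sahai, ``Cryptography with
constant computational overhead,'' in \emph{Proc. ACM STOC}, 2008.

\bibitem{di}
E.~Druk and Y.~Ishai, ``Linear-time encodable codes meeting the
Gilbert-Varshamov bound and their cryptographic applications,'' in \emph{Proc.
ITCS}, 2014.

\bibitem{spielman}
D.~A. Spielman, ``Linear-time encodable and decodable error-correcting codes,''
\emph{IEEE Trans. Inf. Theory}, vol.~42, 1996.

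\bibitem{lupanov}
O.~B. Lupanov, ``On rectifier and switching-and-rectifier schemes,'' \emph{Dokl.
Akad. Nauk SSSR}, vol.~111, 1956.

\end{thebibliography}
\end{document}
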